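# Truthful Secretaries Cannot Be Constant-Competitive in Combinatorial Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the sale of $m$ items to XOS bidders who arrive in random order. Without incentives there is an $e$-competitive algorithm. The best universally truthful mechanism is $O(\log\log m)$-competitive. We prove that no universally truthful mechanism is constant-competitive, even with unlimited computation and arbitrary bundle prices: the ratio is $\Omega(\sqrt{\log\log\log m})$. For adaptive item prices we prove a lower bound of $(\log\log m)^{1/3-o(1)}$, which matches the upper bound up to the exponent. It also follows that no constant number of samples suffices for a universally truthful constant-factor prophet inequality, even for i.i.d. bidders.

## 1. Introduction

Eden, Feldman and Vardi [1], building on Hajiaghayi, Kleinberg and Parkes [2], gave truthful constant-competitive mechanisms for selling identical items to budgeted bidders in random order. The general question behind this work is whether truthfulness costs only a constant factor in random-order markets. The central case is the combinatorial auction with XOS valuations, that is, maxima of nonnegative additive functions.

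### Previous results

- **Without incentives**, there is an $e$-competitive algorithm [3]. For independent bidders, one sample from each distribution gives a constant ratio [4], even for subadditive valuations [5].
- **Truthful constant ratios** are known for unit-demand bidders in random order [6], and for XOS bidders with known distributions [7].
- **For worst-case XOS bidders**, a long line of universally truthful mechanisms [8–12] led to the $O(\log\log m)$-competitive mechanism of Rubinstein and Singla [13]. These mechanisms are built from sampling, sequential item prices and a sale of the grand bundle.
- **With samples**, Dütting et al. [4] asked how many are needed for a truthful constant ratio. They showed that polynomially many suffice, and [13] reduced this to $O(\log\log m)$.

We know of no earlier super-constant lower bound for these problems, even for item prices.

### New results

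**Theorem 1.** For all large $n$ and all $m\ge 2^{2^{n^6}}$, every universally truthful online mechanism for $n$ XOS bidders in random order has competitive ratio $\Omega(\sqrt{\log n})$. As a function of $m$, the ratio is $\Omega(\sqrt{\log\log\log m})$.

**Theorem 2.** For all large $n$ there is an $m$ with $\log\log m=O(n^3\log n)$ for which every adaptive posted-price mechanism has competitive ratio $\Omega(n)$. As a function of $m$, the ratio is at least $(\log\log m)^{1/3-o(1)}$.

**Theorem 3.** Let the buyers be i.i.d. from an unknown distribution over XOS valuations, and give the mechanism $k$ samples per buyer. Every universally truthful online mechanism has ratio $\Omega\big(\sqrt{\log\log\log m}/(k+1)\big)$. A constant-competitive posted-price mechanism needs $k\ge(\log\log m)^{1/3-o(1)}$.

In our $n$-bidder instances, no bidder is worth more than a $3/n$ fraction of the optimum. A large-market assumption of this kind therefore does not help, and neither does mixing in a grand-bundle auction. Together with [13], the best ratio and the sample complexity of the posted-price framework are both $(\log\log m)^{\Theta(1)}$. The lower bounds also apply to subadditive bidders, and to liquid welfare by taking infinite budgets.

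### Idea of the proof

Each item is valuable to at most one bidder, its owner. The order of magnitude of its value is a hidden number with many digits. Each set $U$ of bidders jointly holds the first $\lambda(U)$ digits, in password-protected tables built into their valuations. The mechanism can read whatever the past bidders jointly hold.

Suppose bidder $t$ has the passwords of a set $A$ of past bidders. She then has a small side value for other people's items, on the scale given by their first $\lambda(A\cup\{t\})$ digits. If this is more digits than the mechanism knows, she can pose as an owner. Truthfulness then forces the mechanism to waste items on her at the rate at which it serves owners.

Valuations are fixed in advance, so she cannot be told any passwords. Instead, her valuation decodes them from the bundle she receives. A code ensures that any allocation that depends on what bidder $u$ knows reveals $u$'s passwords. The mechanism must ration the items it has been wasting, and it exposes every bidder whose information it uses to do so. Lemma 5 shows that this costs more than a constant factor.

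The idea that answers betray the sample comes from fingerprinting lower bounds in adaptive data analysis [14, 15]. The code is a small-bias space [16]. The random weights in Lemma 9 are in the spirit of the isolation lemma [17].

## 2. Model and reduction

A deterministic online mechanism gives each arriving bidder a bundle of unsold items and charges her a payment, based on the reports so far. It is *truthful* if, after every history, reporting her true valuation maximizes her value minus her payment. A *universally truthful* mechanism is a distribution over such mechanisms. Its competitive ratio is the worst-case ratio of optimal welfare to expected welfare.

After any history, the outcomes that a bidder can reach form a *menu*. Truthfulness gives each bundle $S$ in the menu a single price $P(S)$, and the bidder receives a best bundle. For any set function $v$, write
$$\mathrm{util}(v)=\max_{S\text{ in the menu}}\big(v(S)-P(S)\big).$$
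A menu bundle is *$\theta$-optimal* for $v$ if it comes within $\theta$ of this maximum.

A *posted-price mechanism* sets item prices in $[0,\infty]$ before each arrival, and the bidder buys a best bundle. The prices may depend on coins and on the full valuations of all earlier bidders. Sold items have price $\infty$.

Throughout, $n$ is large, $K=n^2$, $M$ is the set of items, and $U+i$ means $U\cup\{i\}$.

**Proposition 4.** There are two distributions over profiles of $n$ XOS valuations. In every profile $v_i(M)\le 3K$, and some allocation gives every bidder value at least $K$. For every fixed arrival order:

- **(A)** The first has $m\le 2^{2^{n^6}}$. Under any deterministic truthful mechanism, the first $h$ bidders have expected total value $O(Kh/\sqrt{\log h})$, for all $2\le h\le n$.
- **(B)** The second has $\log\log m=O(n^3\log n)$. Any deterministic posted-price mechanism has expected welfare $O(K)$.

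Theorems 1 and 2 follow by averaging over the coins and the order, and padding with worthless items.

*Proof of Theorem 3.* We may assume $k<n$. Draw a profile from Proposition 4, and let the unknown distribution be uniform over its $n$ members. Take $N=\lfloor\sqrt{n/(k+1)}\rfloor$ buyers. There are $h=(k+1)N$ draws in all, where $\sqrt n/2\le h\le n$. The expected optimum is at least $KN/2$.

Fix the coins and the drawn indices, and order the members by first appearance. Define a mechanism for this order as follows. A member who first appears as a sample gets nothing. One who first appears as a buyer is served as in the given mechanism. Repeat appearances are simulated from the recorded report, and the items they receive are discarded.

This mechanism is truthful, and it uses posted prices if the given one does. So Proposition 4 bounds the value of first appearances. The expected number of buyers who are repeats is at most $Nh/n\le1$. The two ratios are therefore $\Omega(\sqrt{\log n}/(k+1))$ and $\Omega(\sqrt{n/(k+1)})$. ∎

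It remains to prove Proposition 4. The argument is unaffected by renaming bidders, so we take the arrival order to be $1,\dots,n$.

## 3. A combinatorial lemma

Let $H=65n^3$. A *symbol* is a string of $4n$ bits, interpreted as follows.

- The first $n$ bits determine a *weight* $w\in\{1,4,\dots,4^\ell\}$, where $\ell=\lceil\log_2 4n\rceil$. For a uniform symbol, $\Pr[w\ge4^j]=2^{-j}$ for $0\le j\le\ell$. Note that $w<64n^2$.
- Among the values of the last $3n$ bits, $H+1$ specify the *overrides* $0,\dots,H$. The rest specify no override.

A *pattern* $z$ assigns a symbol $z(U)$ to each nonempty $U\subseteq[n]$. Let $Z$ be the number of patterns, and let $w_u$ be the weight of $z(\{u\})$. Define $\lambda_z(U)$ to be the override of $z(U)$ if there is one, and $\sum_{u\in U}w_u$ otherwise. Put $\lambda_z(\emptyset)=0$. A uniform pattern contains an override with probability at most $2^{-n}$.

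For independent weights and $1\le d\le n$,
$$\Pr[w_1>w_2+\dots+w_d]\ge \frac1{16d}.\tag{1}$$
Indeed, choose $j$ with $4d\le2^j<8d$. Since $\mathbb E\min(w,4^j)<2^{j+1}$, Markov's inequality shows that $w_2+\dots+w_d<4^j$ with probability at least $1/2$. Independently, $w_1\ge4^j$ with probability $2^{-j}$.

**Lemma 5.** Let $2\le h\le n$. For each $t\le h$, let $A_t\subseteq[t-1]$, and let $g_t(z)\in[0,1]$ depend only on $(z(U))_{U\subseteq A_t}$. Say that $t$ is *ahead in $z$* if $\lambda_z(A_t+t)>\lambda_z(U)$ for all $U\subseteq[t-1]$. Suppose that
$$\sum_{t\text{ ahead in }z}g_t(z)\le1\quad\text{for every pattern }z.$$
Then $\sum_t\mathbb E\,g_t=O(h/\sqrt{\log h})$, where the expectation is over a uniform pattern.

*Proof.* Let $z$ be uniform among patterns without overrides, and put $\gamma_t=\mathbb E\,g_t(z)$. This changes each expectation by at most $2^{-n}$, so it suffices to bound $\sum_t\gamma_t$. Write $a_t=|A_t|$, and write $s\prec t$ if $A_s+s\subseteq A_t$.

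*Incomparable bidders.* Let $I$ be a set of pairwise incomparable bidders. For each $t\in I$, put the override $64n^3+t$ on $A_t+t$. None of these sets lies inside any $A_s$ with $s\in I$, so the values $g_s$ for $s\in I$ do not change. Every member of $I$ is now ahead. Hence
$$\sum_{t\in I}\gamma_t\le1.\tag{2}$$

*Comparable bidders.* Fix $t$, and put the override $0$ on every $U\not\subseteq A_t$. For $s\prec t$ the value $g_s$ does not change. Bidder $s$ is ahead whenever $w_s$ exceeds the total weight of $(A_t\cap[s-1])\setminus A_s$. This set has at most $a_t-a_s-1$ members, and the event is independent of $g_s(z)$. By (1),
$$\sum_{s\prec t}\frac{\gamma_s}{a_t-a_s}\le16.\tag{3}$$

*Counting.* Write $\sum_t\gamma_t=2\alpha h$, and assume $\alpha>0$. Let $X=\{t:\gamma_t\ge\alpha\}$ and $\Gamma=\sum_{t\in X}\gamma_t\ge\alpha h$. By (2), the comparability graph on $X$ has independence number at most $1/\alpha$.

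We use the Motzkin–Straus theorem [18]. It says that for nonnegative vertex weights $\gamma$, the sum of $\gamma_s\gamma_t$ over ordered pairs that are equal or adjacent is at least $(\sum\gamma_t)^2$ divided by the independence number.

Let $d\le h$ be a power of two. Split $X$ into at most $2h/d$ classes by the value of $\lfloor a_t/d\rfloor$. Applying the theorem in each class, and then Cauchy–Schwarz, gives
$$\Gamma+2\sum_{\substack{s\prec t\text{ in }X\\ a_t-a_s<d}}\gamma_s\gamma_t\ \ge\ \frac{\alpha\Gamma^2d}{2h}\ \ge\ \frac{\alpha^2\Gamma d}{2}.$$
Divide by $d$ and sum over $d$. By (3), the left side sums to at most $2\Gamma+64\Gamma$. Therefore $\alpha^2\log_2h\le132$. ∎

## 4. The code

Let $\eta=1/(nZ)$, and let $Y$ be a finite set of *seeds*. A *position* $c$ assigns a symbol $c(U,y_U)$ to each nonempty $U\subseteq[n]$ and each $y_U\in Y^U$. Given seeds $y\in Y^n$, position $c$ has the pattern $z_c=(c(U,y_U))_U$.

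Let $\chi$ be a nontrivial $\pm1$-valued parity of the bits of a pattern. Its *support* is the union of the sets $U$ whose bits it uses. A *test* $\tau$ consists of such a $\chi$ together with a seed $y_u$ for each $u$ in its support. We say that $\tau$ *names* these pairs $(u,y_u)$. It defines the function $\tau(c)=\chi(z_c)$.

Distinct tests are distinct nontrivial parities of the bits of $c$, and there are at most $Z|Y|^n$ of them. Choose positions at random. By Hoeffding's inequality and a union bound, there is a list $C$ of
$$O\big(\eta^{-4}\log(Z|Y|^n)\big)$$
positions on which every test, and every product of two distinct tests, has average at most $\eta^2/2$ in absolute value. We call $C$ a *code for $Y$*. Inner products and norms on $C$ use the uniform probability measure.

Given seeds $y$ and a function $f:C\to[0,1]$, define
$$\bar f(z)=Z\cdot\mathbb E_c\big[f(c)\,\mathbf 1\{z_c=z\}\big].$$
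Let $A(f)$ be the set of bidders $u$ such that $(u,y_u)$ is named by a test with $|\langle f,\tau\rangle|\ge2\eta$. We say that $f$ *exposes* these bidders.

**Lemma 6.**

(a) At most $2/\eta^2$ tests have $|\langle f,\tau\rangle|\ge\eta$.

(b) We have $0\le\bar f\le2$ and $\mathbb E_z\bar f=\mathbb E_cf$. If $A\supseteq A(f)$, then $\bar f$ is everywhere within $2/n$ of its conditional expectation given $(z(U))_{U\subseteq A}$.

*Proof.* (a) If there are $q$ such tests, then for suitable signs
$$q\eta\le\Big\|\sum\pm\tau\Big\|_2\le\sqrt{q+q^2\eta^2/2}.$$

(b) The mean of $\bar f$ is immediate from the definition. The Fourier coefficient of $\bar f$ at $\chi$ is $\langle f,\tau\rangle$, where $\tau$ consists of $\chi$ and the given seeds. Hence $0\le\bar f\le\bar 1\le1+Z\eta^2/2\le 2$. The conditional expectation deletes exactly the parities whose support is not inside $A$. There are at most $Z$ of these, and each has coefficient below $2\eta$ in absolute value. ∎

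## 5. The instance

### Parameters

The items form $K$ *layers*. Put
$$\delta=n^{-8},\quad \sigma=\eta\delta/2,\quad B=Z^{4n},\quad D=2n,\quad L=D^H,\quad Q_0=\frac{2n}{\eta^2\delta},\quad q_0=1.$$
For $r=1,\dots,K$ in turn, let $C_r$ be a code for $Y_r=[Q_0]\times\dots\times[Q_{r-1}]$, and put
$$\varepsilon_r=\frac1{2B}\min\Big(\frac{\sigma^2}{|C_r|},\,q_{r-1}\Big),\qquad G_r=1+\Big\lceil\frac{10n}{\varepsilon_r}\Big\rceil,\qquad q_r=\frac{G_r^{1-L}}{L|C_r|},$$
$$R_r=\Big\lceil\Big(\frac{6L|C_r|}{\delta q_r}\Big)^2\Big\rceil,\qquad Q_r=n\delta^{-2}L^{n2^nm_r}.$$
Here $m_r$ is the number of items in layer $r$, as defined below.

Let $\theta_r=B\sum_{r'>r}\varepsilon_{r'}$. Since $\varepsilon_{r+1}\le\varepsilon_r/2$,
$$\theta_0\le1,\qquad \theta_{r-1}\le\sigma^2/|C_r|,\qquad\theta_r\le q_r.\tag{4}$$

All random choices below are uniform and independent.

### Items

Layer $r$ has $R_r$ *cells* at each position $c\in C_r$. Each item has a *label* $(x,o)$, with a magnitude $x\in\{0,\dots,L-1\}$ and an owner $o\in\{0,\dots,n\}$. Owner $0$ means nobody. Each cell has exactly $G_r^{L-1-x}$ items with each label $(x,o)$. The labels are assigned to the items of a cell by a random permutation.

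Let $p_r(x)=q_rG_r^x/R_r$. If each item of magnitude $x$ is valued at $p_r(x)$, then the items with a given label at a given position are together worth $1/(L|C_r|)$.

Let $\rho(S;c,x,o)$ be the fraction of these items that lie in $S$, and define
$$f_o^r(S)(c)=\frac1L\sum_x\rho(S;c,x,o).$$
We call $f_i^r(S)$ bidder $i$'s *meter* in layer $r$. The function $\mu_i(S)=\sum_r\mathbb E_cf_i^r(S)(c)$ is additive. It gives value $p_r(x)$ to each item that $i$ owns, and $\mu_i(M)=K$.

### Passwords and tables

For each layer $r$, bidder $u$ draws a *salt* in $[Q_0]$ and a *password* $\pi_u^r\in[Q_r]$. Her seed $y_u^r\in Y_r$ consists of her layer-$r$ salt and the passwords $\pi_u^1,\dots,\pi_u^{r-1}$. These seeds determine a pattern $z_c$ at each $c\in C_r$. Write $\lambda_c=\lambda_{z_c}$.

Write $x$ with $H$ digits in base $D$. Let $\lfloor x\rfloor_d$ keep the $d$ most significant digits and set the rest to zero.

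The *secret* $W_U^r$ is the additive function on layer $r$ that gives value $p_r(\lfloor x\rfloor_{\lambda_c(U)})$ to each item of magnitude $x$ at position $c$. It depends only on the labels of layer $r$ and the seeds $y_u^r$ for $u\in U$.

Let $\Omega_r$ be the set of additive functions on layer $r$ with item values in $\{p_r(0),\dots,p_r(L-1)\}$ and total at most $n+1$. Then $W_U^r\in\Omega_r$ and $|\Omega_r|\le L^{m_r}$.

A *key* for bidder $i$ in layer $r$ is a pair $(U,\kappa)$ with $U\subseteq[n]\setminus\{i\}$ and $\kappa\in[Q_r]^U$. Her *table* has a random entry $T_i^r[U,\kappa]\in\Omega_r$ for each key. We then *plant* the secrets by overwriting
$$T_i^r[U,\pi_U^r]:=W_{U+i}^r\qquad\text{for every }U\subseteq[n]\setminus\{i\}.$$

### Valuations

Fix a bidder $i$, a layer $r$ and a bundle $S$. For a bidder $u$ and a candidate password $\kappa_u\in[Q_r]$, consider all tests $\tau$, in all layers $r'>r$, that name a seed of $u$ whose layer-$r$ password is $\kappa_u$. Let $\beta(u,\kappa_u)$ be the largest value of $|\langle f_i^{r'}(S),\tau\rangle|$ over these tests, or $0$ if there are none. Define
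$$\Psi_i^r[U,\kappa](S)=\prod_{u\in U}\mathrm{clip}\Big(\frac{\beta(u,\kappa_u)}{\eta}-1\Big),\qquad b_i^r(S)=\sum_{U,\kappa}\Psi_i^r[U,\kappa](S)\;T_i^r[U,\kappa](S),$$
where clip truncates to $[0,1]$.

We say that $S$ *unlocks* $U$ in layer $r$ if $\Psi_i^r[U,\pi_U^r](S)=1$. This holds whenever every member of $U$ is exposed by some meter $f_i^{r'}(S)$ with $r'>r$.

Finally, draw $\xi_{i,c}\in\{1,1+\sigma,\dots,2-\sigma\}$ for each position $c$ of each layer. The valuation is
$$v_i(S)=\mathbf 1\{S\ne\emptyset\}+\sum_r\mathbb E_{c\in C_r}\big[\xi_{i,c}\,f_i^r(S)(c)\big]+\sum_r\varepsilon_r\,b_i^r(S).$$
We call the middle term the *main value* and the last term the *bonus*.

**Lemma 7.**

(a) We have $0\le b_i^r\le B$. If each meter changes by at most $\Delta$ in $\|\cdot\|_1$ while the numbers $T_i^r[U,\kappa](S)$ stay fixed, then $b_i^r(S)$ changes by at most $B\Delta$.

(b) The function $v_i$ is XOS, and $\mu_i\le v_i\le2\mu_i+2$.

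*Proof.* (a) By Lemma 6(a), at most $(1+2K/\eta^2)^n\le Z^{3n}$ keys have $\Psi>0$ for any given meters. Each $\Psi$ changes by at most $n\Delta/\eta$, and each entry has total at most $n+1$. Both claims follow from $B=Z^{4n}$.

(b) The two bounds follow from (a) and $\theta_0\le1$. Adding an item $j$ raises the main value by at least $\mu_i(j)$. By (a), it lowers the bonus by at most $\mu_i(j)$. So $v_i$ is monotone.

Fix $S\neq\emptyset$. For $S'\subseteq S$ we have $b_i^r(S)-b_i^r(S')\le\nu^r(S\setminus S')$, where $\nu^r$ is the additive function
$$\nu^r=\sum_{(U,\kappa):\,\Psi_i^r[U,\kappa](S)>0}\Big(T_i^r[U,\kappa]+\frac{n(n+1)}\eta\,\mu_i\Big).$$
Since $\nu^r(M)\le B$, the function $\nu=\sum_r\varepsilon_r\nu^r$ has total at most $1$.

Let $F$ be $v_i$ minus the main value. As $F(S)\ge1$, there is an additive function $a\ge\nu$ on $S$ with $a(S)=F(S)$. For nonempty $S'\subseteq S$,
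$$a(S')\le F(S)-\nu(S\setminus S')\le F(S').$$
Add the main value on $S$ to $a$, and extend by zero outside $S$. By monotonicity, this nonnegative additive function is at most $v_i$ everywhere. It equals $v_i$ at $S$, so $v_i$ is XOS. ∎

In particular $v_i(M)\le3K$, and giving every item to its owner gives each bidder value at least $K$.

**Size.** Let $N_r=\max(BL,m_1,\dots,m_r)$. We have $1/q_{r-1}\le N_{r-1}^2$, so $|C_r|$, $1/\varepsilon_r$ and $G_r$ are all at most $N_{r-1}^{O(1)}$. Hence $N_r\le N_{r-1}^{O(L)}$. Since $\log\log B=O(n)$, this gives $\log\log m=O(K\log L)=O(n^5\log n)$.

## 6. Proof of Proposition 4(A)

Fix a deterministic truthful mechanism, and let $S_t$ be the bundle of bidder $t$. In Sections 6.1–6.3 we also fix $t$ and $r$.

Let $v^{[r]}$ be $v_t$ with the bonus terms of layers $r'>r$ deleted. Then $0\le v_t-v^{[r]}\le\theta_r$, so $S_t$ is $\theta_r$-optimal for $v^{[r]}$. The same holds with $r-1$ in place of $r$.

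### 6.1 Unknown passwords hide their entries

Call $\pi_u^{r'}$ *hidden* if $u\ge t$ and $r'\ge r$. The *view* consists of:

- all labels, salts and weights $\xi$;
- all passwords that are not hidden;
- all tables of bidders $1,\dots,t-1$;
- the tables of bidder $t$ in layers $1,\dots,r$.

The view determines bidder $t$'s menu, the function $v^{[r]}$, and the patterns in layer $r$.

The *ideal experiment* is the same as the real one, except that in layers $r'\ge r$ we do not plant at keys with $U\not\subseteq[t-1]$.

**Lemma 8.** The real and ideal views have total variation distance at most $K\delta$.

*Proof.* Switch the layers from real to ideal one at a time, in the order $K,K-1,\dots,r$.

Consider the step for layer $r'$. In higher layers, the only planted entries left in the view are secrets of subsets of $[t-1]$, and these involve no hidden password. Lower layers, and the secrets of layer $r'$ itself, do not involve layer-$r'$ passwords. So the vector $\pi$ of hidden layer-$r'$ passwords affects the view only through where the secrets are planted in layer $r'$.

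Condition on all random choices other than $\pi$ and the layer-$r'$ tables. The two experiments differ in $E\le n2^n$ planted entries. Given $\pi$, the likelihood ratio $\Lambda_\pi$ of the real tables to the ideal ones is $|\Omega_r|^E$ times the indicator that these entries hold their secrets.

Take expectations under the ideal tables. If $\pi$ and $\pi'$ differ in every coordinate, they specify disjoint entries, so $\mathbb E\Lambda_\pi\Lambda_{\pi'}=1$. Otherwise $\mathbb E\Lambda_\pi\Lambda_{\pi'}\le|\Omega_{r'}|^E$. Here, and in the likelihood ratio, the set of possible entries is that of the layer being switched, $\Omega_{r'}$. Hence the average of $\Lambda_\pi$ over $\pi$ has variance at most $n|\Omega_{r'}|^E/Q_{r'}\le\delta^2$. By Cauchy–Schwarz, the step costs at most $\delta$ in total variation. ∎

For $c\in C_r$, let $d_c=\max_{U\subseteq[t-1]}\lambda_c(U)$. This is the number of digits that the past bidders hold at $c$. The ideal experiment has two properties, both immediate from the construction.

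**(I1)** The layer-$r$ salts of bidders $u\ge t$ are independent of the labels, $v_1,\dots,v_{t-1}$ and $v^{[r-1]}$, taken together.

**(I2)** Condition on all random choices except the labels of layer $r$. In that layer, condition also on which items bidders $1,\dots,t-1$ own, on the labels of those items, and on $\lfloor x\rfloor_{d_c}$ for every item at every position $c$. This fixes $v_1,\dots,v_{t-1}$, and hence the menu. The cells remain independent, and each is labelled uniformly subject to these constraints.

### 6.2 Only past bidders are exposed

**Lemma 9.** With probability at least $1-(K+2)\delta$, we have $A(f_t^r(S_t))\subseteq[t-1]$.

*Proof.* Write $f=f_t^r(S_t)$. For $c\in C_r$, let $V_c(a)$ be $\mathrm{util}(v^{[r-1]})$ with $\xi_{t,c}$ replaced by $a$. This function is convex, with slopes in $[0,1/|C_r|]$. Define
$$\phi^+(c)=|C_r|\,\frac{V_c(\xi_{t,c}+\sigma)-V_c(\xi_{t,c})}{\sigma},\qquad \phi^-(c)=|C_r|\,\frac{V_c(\xi_{t,c})-V_c(\xi_{t,c}-\sigma)}{\sigma}.$$
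Then $0\le\phi^-\le\phi^+\le1$. Since $S_t$ is $\theta_{r-1}$-optimal,
$$V_c(\xi_{t,c}\pm\sigma)\ge V_c(\xi_{t,c})-\theta_{r-1}\pm\sigma f(c)/|C_r|.$$
By (4), this gives $\phi^--\sigma\le f\le\phi^++\sigma$.

The function $V_c$ does not depend on $\xi_{t,c}$. So the average of $\phi^+(c)-\phi^-(c)$ over $\xi_{t,c}$ telescopes and is at most $\sigma$. Hence $\mathbb E\|f-\phi^+\|_1\le2\sigma=\eta\delta$. By Markov's inequality, with probability at least $1-\delta$, every test with $|\langle f,\tau\rangle|\ge2\eta$ has $|\langle\phi^+,\tau\rangle|\ge\eta$.

At most $2/\eta^2$ tests have the latter property, and they are determined by the view. In the ideal experiment they are independent of the layer-$r$ salts of bidders $u\ge t$, by (I1). So one of them names the true seed of such a bidder with probability at most $2n/(\eta^2Q_0)=\delta$. Lemma 8 transfers this bound to the real experiment at a cost of $K\delta$. ∎

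### 6.3 Truthfulness forces waste

**Lemma 10.** With probability at least $1-(K+1)\delta$, the following holds for all $c\in C_r$. If $S_t$ unlocks some $U\subseteq[t-1]$ in layer $r$ with $\lambda_c(U+t)>d_c$, then
$$f_0^r(S_t)(c)\ge f_t^r(S_t)(c)-1/n.$$

*Proof.* We show that in the ideal experiment, with probability at least $1-\delta$, the statement holds for every menu bundle $S$ that is $\theta_r$-optimal for $v^{[r]}$. This event is determined by the view, so Lemma 8 then finishes the proof.

Drop the subscript $r$ from the parameters, and condition as in (I2). Let $\omega$ be the labelling of layer $r$. Let $v_\omega$ be the resulting function $v^{[r]}$, and put $X(\omega)=\mathrm{util}(v_\omega)$.

For a fixed bundle $S$, the labelling affects $v_\omega(S)$ in two ways.

1. It affects the meter $f_t^r(S)$. If the meter changes by $\Delta$ in $\|\cdot\|_1$, then the main value and the bonus of lower layers together change by at most $3\Delta$, by Lemma 7(a).
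2. It affects the entries $W_{U+t}^r$ for $U\subseteq[t-1]$. Their coefficients $\Psi$ do not depend on $\omega$.

*Concentration.* Relabelling one cell changes every $v_\omega(S)$ by at most
$$\frac{3+\varepsilon2^n(n+1)}{R|C|}\le\frac4{R|C|}.$$
The same bound therefore holds for $X$. There are $R|C|$ independent cells, so the Efron–Stein inequality gives $\operatorname{Var}X\le8/R$.

*A swap.* Fix $c$ with $d_c<H$. Fix a magnitude $x$ whose $(d_c+1)$-st digit is not $D-1$, and obtain $x'$ by increasing that digit by one. In every cell at position $c$, pick a random item labelled $(x,t)$ and a random item labelled $(x',0)$, and exchange their labels. Call the result $\omega'$.

The exchange respects the conditioning and is reversible, so $\omega'$ has the same law as $\omega$. Hence $\mathbb E|X(\omega')-X(\omega)|\le6/\sqrt R$. There are at most $L|C|$ pairs $(c,x)$. By Markov's inequality and the choice of $R$, with probability at least $1-\delta$ they all satisfy
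$$\mathbb E[X(\omega')\mid\omega]\le X(\omega)+q.$$

Fix such an $\omega$ and a $\theta_r$-optimal bundle $S$. The menu is the same under $\omega'$, so $X(\omega')\ge v_{\omega'}(S)-P(S)$. Therefore
$$\mathbb E[v_{\omega'}(S)\mid\omega]-v_\omega(S)\le q+\theta_r\le2Rp(x).\tag{5}$$

*The effect of the swap.* Let $g=\rho(S;c,x,t)-\rho(S;c,x',0)$, and suppose $g>0$. The swap changes the meter by at most $Rp(x)$ in $\|\cdot\|_1$, which costs at most $3Rp(x)$. The expected change in $W_{U+t}^r(S)$ is
$$Rg\,\big(p(\lfloor x'\rfloor_\lambda)-p(\lfloor x\rfloor_\lambda)\big),\qquad\text{where }\lambda=\lambda_c(U+t).$$
This is always nonnegative. If $\lambda>d_c$, then $\lfloor x'\rfloor_\lambda\ge x+1$, so it is at least $Rg(G-1)p(x)$.

If $S$ unlocks such a $U$, then (5) gives $\varepsilon g(G-1)-3\le2$, and so $g\le1/(2n)$. Finally, average over $x$. The map $x\mapsto x'$ is injective, and we excluded a $1/D=1/(2n)$ fraction of the magnitudes. ∎

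### 6.4 Conclusion

Lemmas 9 and 10 hold for all pairs $(t,r)$ except with probability $nK(2K+3)\delta\le1/n$. The exceptional event contributes at most $3Kh/n$ to the expected value of the first $h$ bidders. Fix an outcome in which the lemmas hold for all pairs.

Write $f_t^r=f_t^r(S_t)$ and $A_t^r=A(f_t^r)\subseteq[t-1]$. Call $t$ *quiet in layer $r$* if
$$A_t^r\subseteq\bigcup_{r'>r}A_t^{r'}.$$
As $r$ decreases, this union grows after every layer in which $t$ is not quiet. So each bidder is quiet in all but at most $n$ layers. If $t$ is quiet in layer $r$, then $S_t$ unlocks $A_t^r$ in that layer.

Fix $r$, and define "ahead" as in Lemma 5 using the sets $A_t^r$. The bundles are disjoint, so $\sum_tf_0^r(S_t)(c)\le1$. Lemma 10 therefore gives
$$\sum_{t\text{ quiet, ahead in }z_c}f_t^r(c)\le2\qquad\text{for every }c\in C_r.$$
Since $\bar1\le2$, it follows that for every pattern $z$,
$$\sum_{t\text{ quiet, ahead in }z}\bar f_t^r(z)\le4.$$

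For quiet $t$, let $g_t$ be the conditional expectation of $\bar f_t^r$ given $(z(U))_{U\subseteq A_t^r}$. For other $t$, let $g_t=0$. By Lemma 6(b), the functions $g_t/6$ satisfy the hypothesis of Lemma 5. Hence
$$\sum_{t\le h\text{ quiet}}\mathbb E_cf_t^r(c)=O(h/\sqrt{\log h}).$$
Summing over the layers gives
$$\sum_{t\le h}\mu_t(S_t)\le hn+O(Kh/\sqrt{\log h}).$$
Since $K=n^2$ and $v_t\le2\mu_t+2$, this proves Proposition 4(A). ∎

## 7. Proof of Proposition 4(B)

Under item prices, a bidder's purchases can also record prices far below her main values. We add items for this purpose.

### Changes to the instance

1. Let $H=n$, again with $D=2n$ and $L=D^H$. Let $\lambda_z(U)$ be the number of $u\in U$ for which the first bit of $z(\{u\})$ is $1$. Set every $\xi_{i,c}=1$.

2. Add labels $(x,(i,d))$ for $i,d\in[n]$, with the same multiplicities as before. These items are *probes* owned by $i$. A probe adds $\varepsilon_rp_r(\lfloor x\rfloor_d)/4$ to her main value. Write $a_i(j)$ for the main value of an item $j$ that she owns. Table entries may now have total up to $2n^2$.

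3. Bidder $i$ has $n+1$ meters in each layer, namely $f_i^r$ and $f_{(i,d)}^r$ for $d\in[n]$. The maximum defining $\beta$ ranges over all of them. Her table entries are evaluated only on the items of $S$ that she does not own.

4. Choose the bonus scales in the opposite order:
$$\varepsilon_K=\frac1{2B},\qquad G_r=\lceil16/\varepsilon_r\rceil,\qquad\varepsilon_{r-1}=\frac{\varepsilon_rG_r^{-L}}{16B}.$$
Then define $C_r,q_r,p_r,Q_r$ as before, using $R_r=4n^4L^2|C_r|/\delta$.

Now $\log G_1\le O(L)^K\log B$ and $\log m_r=O(\log N_{r-1}+L\log G_1)$. Hence $\log\log m=O(K\log L)=O(n^3\log n)$.

Lemma 7(a), Lemma 8, (I1) and (I2) hold with the same proofs. An owned item $j$ of magnitude $x$ in layer $r$ affects the bonus only through the meters, and only in lower layers. The effect is at most $\varepsilon_rG_r^{-L}p_r(x)/8\le a_i(j)/2$. This gives the following facts about marginal values.

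- An owned item $j$ has marginal value at least $a_i(j)/2$. When added to a nonempty bundle, it has marginal value at most $3a_i(j)/2$.
- Any other item has nonnegative marginal value. If the bundle unlocks $U$ in layer $r$, such an item $j$ in that layer has marginal value at least $\varepsilon_rW_{U+i}^r(j)$.

So $v_i$ is monotone. The rest of the XOS argument in Lemma 7 applies, with $\mu_i$ giving value $p_r(x)$ to every owned item, including probes. The probes and the bonus are each worth at most $1$ in total, so
$$v_i(S)\le3+\sum_r\mathbb E_cf_i^r(S)(c).\tag{6}$$
Bidders who buy at most one item contribute $O(n)$ in total. We ignore them from now on.

### What the prices can depend on

Fix $t$ and $r$, and drop the index $r$. Let $\mathrm{cheap}(c,x,o;P)$ be the fraction of the items labelled $(x,o)$ at position $c$ that are offered to $t$ at a price below $P$. For $d\in[n]$, define
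$$e_d(c)=\frac1L\sum_x\mathrm{cheap}\big(c,x,0;\ \varepsilon p(\lfloor x\rfloor_d)\big).$$

Except with probability $(K+2)\delta$, both of the following hold.

**(E1)** Take any position $c$ and any two labels that are not owned by earlier bidders and have the same $\lfloor x\rfloor_{d_c}$. Their values of cheap at $c$ differ by at most $1/n$, for every threshold of the form $2p(x'')$ or $\varepsilon p(x'')$.

**(E2)** None of the functions $e_d$ exposes $t$.

Both events are determined by the view. By Lemma 8, it suffices to show that each fails with probability at most $\delta$ in the ideal experiment.

For (E1), condition as in (I2), which fixes the prices. The two fractions have the same mean, and each is an average of $R$ independent variables in $[0,1]$. By Chebyshev's inequality, each deviates from its mean by more than $1/(2n)$ with probability at most $n^2/R$. There are at most $4n^2L^2|C|$ such fractions, so a union bound suffices.

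For (E2), the functions $e_d$ are independent of $t$'s salt, by (I1). By Lemma 6(a), one of them exposes $t$ with probability at most $2n/(\eta^2Q_0)=\delta$.

The event that (E1) or (E2) fails for some pair $(t,r)$ contributes $O(K)$ to the expected welfare. Assume from now on that they always hold.

### Comparing purchases

Evaluate all meters at $S_t$. We have three inequalities.

**(P1)** $f_{(t,d)}(c)\le e_d(c)+1/n$.

A purchased probe costs less than $\varepsilon p(\lfloor x\rfloor_d)$. Apply (E1) to the labels $(x,(t,d))$ and $(x,0)$.

**(P2)** If $d>d_c$, then $f_t(c)\le f_{(t,d)}(c)+2/n$.

Pair $x$ with $x'$ as in Lemma 10. A purchased item labelled $(x,t)$ costs less than $2p(x)$. A probe labelled $(x',(t,d))$ has main value at least $\varepsilon Gp(x)/4\ge4p(x)$, so it is bought whenever it costs less than $2p(x)$. Apply (E1) and average over $x$.

**(P3)** If $S_t$ unlocks $U$ and $\lambda_c(U+t)=d$, then $e_d(c)\le f_0(c)$.

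Every item counted by $e_d(c)$ costs less than the marginal value it would have if added to $S_t$. So it must already be in $S_t$.

### Conclusion

Let $A_t^r$ be the set of bidders exposed by any of $t$'s meters in layer $r$. Define "quiet" as before. Again each bidder is quiet in all but at most $n$ layers.

Suppose $t$ is quiet in layer $r$. Then $S_t$ unlocks $U=A_t^r\cap[t-1]$. For any pattern $z$, let $d=\lambda_z(U)+1$, and define two modified patterns:

- $z^\circ$ sets the first bit of $z(\{u\})$ to $0$ for every $u\in[t-1]\setminus A_t^r$;
- $z^+$ sets the first bit of $z(\{t\})$ to $1$.

Positions with pattern $z^\circ$ have $d_c=d-1$. Positions with pattern $z^+$ have $\lambda_c(U+t)=d$. Write $\approx$ and $\lesssim$ for equality and inequality up to an additive $O(1/n)$. Then
$$\bar f_t(z)\approx\bar f_t(z^\circ)\lesssim\bar f_{(t,d)}(z^\circ)\approx\bar f_{(t,d)}(z)\lesssim\bar e_d(z)\approx\bar e_d(z^+)\le\bar f_0(z^+).$$
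The three approximate equalities follow from Lemma 6(b), the last one using (E2). The three inequalities are (P2), (P1) and (P3), in that order.

The map $z\mapsto z^+$ is two-to-one. Averaging over $z$ therefore gives
$$\mathbb E_cf_t^r(S_t)(c)\le2\,\mathbb E_cf_0^r(S_t)(c)+O(1/n).$$
The bundles are disjoint, so the quiet bidders together contribute $O(1)$ to (6) in each layer. There are at most $n^2=K$ pairs $(t,r)$ that are not quiet, and each contributes at most $1$. The welfare is $O(K)$. ∎

## 8. What remains open

For general universally truthful mechanisms, the ratio lies between $\Omega(\sqrt{\log\log\log m})$ and $O(\log\log m)$. Our valuations are XOS, and the submodular case remains open. Theorem 1 does not cover mechanisms that are only truthful in expectation. It also does not rule out an efficient constant-factor offline mechanism. It does show that a universally truthful one cannot work by approaching the bidders one at a time and settling each allocation before hearing from the next.

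## References

1. A. Eden, M. Feldman, A. Vardi. Truthful secretaries with budgets. arXiv:1504.03625.
2. M. Hajiaghayi, R. Kleinberg, D. Parkes. Adaptive limited-supply online auctions. EC 2004.
3. T. Kesselheim, K. Radke, A. Tönnis, B. Vöcking. An optimal online algorithm for weighted bipartite matching and extensions to combinatorial auctions. ESA 2013.
4. P. Dütting, T. Kesselheim, B. Lucier, R. Reiffenhäuser, S. Singla. Online combinatorial allocations and auctions with few samples. FOCS 2024.
5. S. Chawla, T. Dang. A constant-factor single-sample prophet inequality for subadditive valuations. arXiv:2611.31685.
6. R. Reiffenhäuser. An optimal truthful mechanism for the online weighted bipartite matching problem. SODA 2019.
7. M. Feldman, N. Gravin, B. Lucier. Combinatorial auctions via posted prices. SODA 2015.
8. S. Dobzinski, N. Nisan, M. Schapira. Truthful randomized mechanisms for combinatorial auctions. STOC 2006.
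9. P. Krysta, B. Vöcking. Online mechanism design (randomized rounding on the fly). ICALP 2012.
10. S. Dobzinski. Breaking the logarithmic barrier for truthful combinatorial auctions with submodular bidders. STOC 2016.
11. S. Assadi, S. Singla. Improved truthful mechanisms for combinatorial auctions with submodular bidders. FOCS 2019.
12. S. Assadi, T. Kesselheim, S. Singla. Improved truthful mechanisms for subadditive combinatorial auctions: breaking the logarithmic barrier. SODA 2021.
13. A. Rubinstein, S. Singla. Improved combinatorial auctions with and without samples. arXiv:2610.17517.
14. M. Hardt, J. Ullman. Preventing false discovery in interactive data analysis is hard. FOCS 2014.
15. T. Steinke, J. Ullman. Interactive fingerprinting codes and the hardness of preventing false discovery. COLT 2015.
16. J. Naor, M. Naor. Small-bias probability spaces: efficient constructions and applications. SIAM J. Comput. 22, 1993.
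17. K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. Combinatorica 7, 1987.
18. T. Motzkin, E. Straus. Maxima for graphs and a new proof of a theorem of Turán. Canad. J. Math. 17, 1965.
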